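\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ddc}{dd^c}
\newcommand{\supp}{{\rm supp}}
\newcommand{\Per}{{\rm Per}}
\newcommand{\Rat}{{\rm Rat}}
\newcommand{\Tb}{T_{\rm bif}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bw}{{\bf w}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}

\title{Equidistribution towards the bifurcation current for all multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(f_\la)$ be an algebraic family of rational maps of degree $d\geq 2$
and $\Per_n(w)$ the hypersurface of parameters with a cycle of period $n$
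and multiplier $w$. We prove that $d^{-n}[\Per_n(w)]$ converges to the
bifurcation current for every $w\in\C$. More generally, the parameters with
$p$ cycles of comparable periods and arbitrary prescribed multipliers are
equidistributed towards the $p$-th power of this current. The first result
also holds for non-algebraic families which contain a hyperbolic map.
\end{abstract}

\section{Introduction}

Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family of rational maps of
degree $d\geq 2$ on $\P^1$, parametrized by a connected complex manifold.
Let $\mu_\la$ denote the measure of maximal entropy of $f_\la$ and
$L(\la):=\int\log f_\la^\#\,d\mu_\la$ its Lyapunov exponent, where $f^\#$ is
the norm of the derivative of $f$ in the spherical metric. The function $L$
is continuous, plurisubharmonic (psh) and at least equal to
$\frac12\log d$. The current $\Tb:=\ddc L$, with the normalization
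$\ddc\log|z|=\delta_0$, is {\it the bifurcation current}. DeMarco showed
that its support is the bifurcation locus \cite{DeMarco1,DeMarco2}. Its
powers $\Tb^p$ were introduced by Bassanelli and Berteloot \cite{BB1}.
The family is {\it algebraic} if $\Lambda$ is quasi-projective and
$\la\mapsto f_\la$ is a morphism to the space $\Rat_d$ of all rational maps
of degree $d$.

For $w\in\C$, let $\Per_n(w)$ be the hypersurface of parameters $\la$ such
that $f_\la$ has a cycle of period $n$ and multiplier $w$. The
multiplicities are specified in Section \ref{section_loci}. A basic problem
in the subject is to know whether these hypersurfaces are equidistributed
towards $\Tb$ for {\it every} $w$; the surveys \cite{Berteloot,Dujardin1}
describe its context. We solve it for all algebraic families, and in
particular for $\Rat_d$.

\begin{theorem} \label{th_main}
Let $(f_\la)_{\la\in\Lambda}$ be an algebraic family of rational maps of
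degree $d\geq 2$. Then for every $w\in\C$, the currents $d^{-n}[\Per_n(w)]$
converge to $\Tb$ as $n\to\infty$.
\end{theorem}

This is the case $p=1$ of the next statement. For $\bn=(n_1,\ldots,n_p)$ and
$\bw=(w_1,\ldots,w_p)$, let $[\Per_\bn(\bw)]$ be the current of integration
on the codimension $p$ locus of parameters having, for each $i$, a cycle of
period $n_i$ and multiplier $w_i$, see again Section \ref{section_loci}.
Write $|\bn|:=n_1+\cdots+n_p$. We consider sequences of pairs $(\bn,\bw)$
such that, for some constant $\kappa>0$,
\begin{equation} \label{eq_seq}
n:=\max_i n_i\to\infty,\qquad \min_i n_i\geq\kappa n,\qquad
\max_i\log^+|w_i|=o(n).
\end{equation}

\begin{theorem} \label{th_main_bis}
Let $(f_\la)_{\la\in\Lambda}$ be an algebraic family of rational maps of
degree $d\geq 2$ and $1\leq p\leq\dim\Lambda$. Then
$d^{-|\bn|}[\Per_\bn(\bw)]\to\Tb^p$ along any sequence satisfying
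(\ref{eq_seq}).
\end{theorem}

The multipliers may be attracting, indifferent or repelling. For $p=2d-2$
and the family of maps fixing $0,1,\infty$, the limit is the bifurcation
measure. In codimension 1, algebraicity can be replaced by a hypothesis on a
single parameter. Theorem \ref{th_potential} below also gives the
convergence of the potentials.

\begin{theorem} \label{th_hol}
Let $(f_\la)_{\la\in\Lambda}$ be a holomorphic family of rational maps of
degree $d\geq 2$ containing a hyperbolic or a postcritically finite map.
Then $d^{-n}[\Per_n(w)]\to\Tb$ for every $w\in\C$.
\end{theorem}

The difficulty is to pass from almost every target to a given one. Dinh and
Sibony overcame the same difficulty for the preimages of a hypersurface
under an endomorphism of $\P^k$ \cite{DS1}, and our method comes from their
study of asymptotic contraction. They use pluripotential theory to bound the
sums, along orbits, of the logarithm of the distance to the critical set.
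They deduce that along most orbits the map can be inverted on balls of
controlled radius, and that such balls are large enough to be detected by
the normalized potentials. They also use the fact that the limits of these
potentials vanish on the support of the equilibrium measure.

We apply these ideas to a critical orbit, viewed as a function of the
parameter. Suppose that $\dim\Lambda=1$ and that $c(\la)$ is a critical
point. A circle of radius $e^{-n}$ changes the normalized potentials only by
$O(nd^{-n})$. So the solutions of $f_\la^n(c)-c=a$, averaged over
$|a|=e^{-n}$, approximate very well the part of $\Tb$ due to $c$. We show
that for most of them, the critical orbit can be followed backwards on a
ball of radius $e^{-o(n)}$, both in the phase space and in the parameter
space. Rouch\'e's theorem then produces a nearby cycle with any prescribed
multiplier. This gives a lower bound by $\Tb$, valid in every holomorphic
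family. An excess of mass is ruled out by a degree count, or by the maximum
principle. The self-intersection inequalities used in \cite{DS1} are not
needed here.

The first result of this type is due to Levin, for the quadratic family and
$w=0$ \cite{Levin}. Bassanelli and Berteloot proved the convergence in every
holomorphic family when $|w|<1$, and after averaging $w$ over a circle
\cite{BB2}; see also \cite{DF,Okuyama} for $w=0$. For the family of all
polynomials of degree $d$, they treated $|w|\leq 1$ \cite{BB3}. For the same
family, arbitrary multipliers were obtained by Buff and Gauthier when $d=2$
\cite{BG} and by Gauthier for every $d$ \cite{Gauthier}. These proofs rely on
special features of the space of polynomials. In higher codimension, Favre
and Gauthier considered polynomials with attracting cycles \cite{FG}.
Gauthier, Okuyama and Vigny proved the convergence in algebraic families,
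with exponential speed, after averaging $\bw$ over a torus, and deduced the
equidistribution of hyperbolic components in the moduli space \cite{GOV}. As
far as we know, for non-attracting multipliers in $\Rat_d$, all previous
statements involve an average or discard an unspecified exceptional set of
multipliers.

Some other ingredients have a history. The expansion along typical critical
orbits was studied by Graczyk and \'Swi\c{a}tek for unicritical polynomials
\cite{GS} and by De Th\'elin, Gauthier and Vigny in general families
\cite{DGV}. The use of the graphs of a critical orbit as currents follows
Dujardin \cite{Dujardin2}, and Lemma \ref{lemma_transversal} is a volume
argument in the spirit of Briend and Duval \cite{BD}. The local model of
Section \ref{section_cycles} is the one behind the small copies of the
Mandelbrot set, see McMullen \cite{McMullen}. Our degree count rests on an
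estimate from \cite{GOV}.

Two questions are left open. The first is whether the condition
$\min n_i\geq\kappa n$, which is void for $p=1$, can be removed from Theorem
\ref{th_main_bis}. The second concerns non-algebraic families with no
parameter as in Theorem \ref{th_potential}. For these we only prove the
lower bound, see Proposition \ref{prop_lower}.

\section{Multiplier loci} \label{section_loci}

We recall some facts from \cite[Chapter 4]{Silverman} and \cite{Berteloot}.
Let $X_n\subset\Lambda\times\P^1$ be the divisor of the $n$-th dynatomic
polynomial. These effective divisors are characterized by the property that
$\sum_{k|n}X_k$ is the divisor $\{f_\la^n(z)=z\}$. The projection
$X_n\to\Lambda$ is finite, of degree $d_n=d^n+O(d^{n/2})$. Near a point of
exact period $n$, an equation of $X_n$ is $f_\la^n(z)=z$. At the other points
of $X_n$ we have $(f_\la^n)'(z)=1$. There is a holomorphic function $P_n$ on
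$\Lambda\times\C$, which is a monic polynomial of degree $d_n/n$ in $w$, such
that
$$P_n(\la,w)^n=\prod_{(\la,z)\in X_n}\big(w-(f_\la^n)'(z)\big).$$

Consider in $\Lambda\times(\P^1)^p$ the system
\begin{equation} \label{eq_system}
(\la,z_i)\in X_{n_i}\quad\mbox{and}\quad (f_\la^{n_i})'(z_i)=w_i
\qquad\mbox{for } 1\leq i\leq p.
\end{equation}
Locally it consists of $2p$ holomorphic equations, and the ideal which they
generate does not depend on the charts used to compute the derivatives. The
components of the set of solutions have dimension at least $\dim\Lambda-p$.
Let $Z$ be the sum of those of dimension exactly $\dim\Lambda-p$, with their
intersection multiplicities. If $\pi$ is the projection to $\Lambda$, define
$$[\Per_\bn(\bw)]:=\frac{1}{n_1\cdots n_p}\,\pi_*[Z].$$
The denominator accounts for the choice of a point in each cycle. Components
of larger dimension have to be discarded: they occur, for instance, when the
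same cycle can be taken twice. If $p=1$ and $P_n(\cdot,w)\not\equiv 0$, the
formula for the divisor of a norm gives the usual definition
$[\Per_n(w)]=\ddc\log|P_n(\cdot,w)|$.

Define the continuous psh functions
$$L_n(\la):=d^{-n}\sum_{P_n(\la,\rho)=0}\log^+|\rho|,$$
where the roots $\rho$ are repeated according to their multiplicities. We
need the following result of Gauthier, Okuyama and Vigny
\cite[Theorem 3.1]{GOV}.

\begin{theorem} \label{th_gov}
There are positive numbers $\ep_n\to0$, depending only on $d$, such that
$|L_n(f)-L(f)|\leq\ep_n(1+\log^+\|F\|)$ for every $f\in\Rat_d$. Here $F$ is a
homogeneous lift of $f$ whose resultant has modulus $1$, and $\|F\|$ is the
largest modulus of its coefficients.
\end{theorem}

In \cite{GOV} the sum is divided by $d_n$, and the error is expressed with
$\log\max f^\#$ and the sup-norm of the Green function of $F$ on the unit
sphere. Both quantities are $O(1+\log^+\|F\|)$, and so is $L(f)$. This gives
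the form above.

\begin{proposition} \label{prop_upper}
Assume that the family is algebraic and that $\Lambda$ is a closed
subvariety of $\C^s$. There is a constant $C>0$ with the following property.
Let $Y\subset\Lambda$ be a smooth closed algebraic subvariety of pure
dimension $p$, and $[\Per_\bn(\bw)]_Y$ the measure associated with the family
restricted to $Y$. Then $\int_Y\Tb^p\leq C\deg Y$, and for all $\bn,\bw$ the
mass of $d^{-|\bn|}[\Per_\bn(\bw)]_Y$ is at most
$$\int_Y\Tb^p+C\big(\max_i\ep_{n_i}\big)\deg Y.$$
\end{proposition}

\proof
Isolated solutions of (\ref{eq_system}) persist, with their total
multiplicity, when $\bw$ is perturbed. So their number over $Y$ is at most
the number $\Delta$ of solutions for a Zariski generic $\bw$. Outside a
proper algebraic subset of $Y$, each $X_{n_i}$ is locally a sum of graphs.
If $\rho_{i,j}(\la)$ are the corresponding multipliers, then
$n_id^{n_i}L_{n_i}=\sum_j\log^+|\rho_{i,j}|$. The measure
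$\bigwedge_i\ddc\log^+|\rho_{i,j_i}|$ is the average, over $\bw$ in the unit
torus, of the counting measure on $\{\rho_{i,j_i}=w_i,\ 1\leq i\leq p\}$.
Almost every point of the torus is generic. Removing a proper algebraic
subset of $Y$ changes neither $\Delta$ nor the mass of a product of currents
with continuous potentials. Hence
$$\frac{d^{-|\bn|}\Delta}{n_1\cdots n_p}
=\int_Y\ddc L_{n_1}\wedge\ldots\wedge\ddc L_{n_p}.$$

We use a classical comparison. If $u,v$ are continuous psh functions on $Y$
with $v-u\to+\infty$ at infinity, and $R$ is a positive closed current of
bidimension $(1,1)$, then $\int\ddc u\wedge R\leq\int\ddc v\wedge R$. This
follows from Stokes' formula applied to $\max(u+t,v)-v$, with $t\to+\infty$.

Let $\phi:=\frac12\log(1+\|\la\|^2)$, so that $\int_Y(\ddc\phi)^p=\deg Y$.
The quotient of a monomial of degree $2d$ in the coefficients of a lift by
its resultant is a regular function on $\Rat_d$, hence a polynomial in
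$\la$. With the notation of Theorem \ref{th_gov}, we get
$\log^+\|F_\la\|\leq C(1+\phi)$. Therefore $L\leq C(1+\phi)$ and
$L_{n_i}\leq L+\ep(1+\phi)$ with $\ep:=C\max\ep_{n_i}$. Applying the
comparison to one factor at a time gives
$\int_Y\Tb^j\wedge(\ddc\phi)^{p-j}\leq C\deg Y$ for $0\leq j\leq p$, and
$$\int_Y\ddc L_{n_1}\wedge\ldots\wedge\ddc L_{n_p}
\leq\int_Y(\Tb+2\ep\,\ddc\phi)^p.$$
It remains to expand the last product.
\endproof

\section{Plurisubharmonic functions and marked points} \label{section_psh}

In Sections \ref{section_psh} to \ref{section_cycles}, $U$ is a ball in
$\C^p$ and the family is defined on a larger ball, together with a
holomorphic lift $F_\la:\C^2\to\C^2$. We fix a compact set $K\subset U$ and
a compact neighbourhood $K'\subset U$ of $K$. Let $\beta:=\ddc\|\la\|^2$, let
$\omega$ be the Fubini-Study form of mass 1 on $\P^1$, and let
$[z,z']:=|Z\wedge Z'|/(\|Z\|\|Z'\|)$ be the chordal distance. The letter $C$
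denotes constants which may change from line to line.

For bounded psh functions $u_i$ on $U$, let
$\nu:=\ddc u_1\wedge\ldots\wedge\ddc u_p$, see \cite{BT,Demailly}. The
Chern-Levine-Nirenberg inequalities say that
$\nu(K)\leq C\prod\|u_i\|_\infty$, and that
$\int_K|\varphi|d\nu\leq C\|\varphi\|_{L^1(K')}\prod\|u_i\|_\infty$ for
$\varphi$ psh. In particular, $\nu$ has no mass on proper analytic sets. The
next lemma transfers estimates from one such measure to another.

\begin{lemma} \label{lemma_compare}
Let $u_i,u_i'$, $1\leq i\leq p$, be continuous psh functions on $U$, bounded
by a constant $C_0$, with $|u_i-u_i'|\leq\eta$. Let $\nu,\nu'$ be the
associated measures. Let $\varphi,\psi$ be psh functions with
$\varphi\leq M$ and $|\psi|\leq M$, where $M\geq1$ and
$\varphi\equiv-\infty$ is allowed. Then
\begin{align*}
\nu(K\cap\{\varphi\leq\psi\})&\leq\nu'(K'\cap\{\varphi<\psi+1\})+C\eta M,\\
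\nu(K\cap\{\varphi\geq\psi\})&\leq\nu'(K'\cap\{\varphi>\psi-1\})+C\eta M,
\end{align*}
where $C$ depends only on $K,K',U$ and $C_0$.
\end{lemma}

\proof
The function $\theta:=\max(\varphi,\psi+1)-\max(\varphi,\psi)$ takes values
in $[0,1]$. It equals 1 on $\{\varphi\leq\psi\}$ and 0 on
$\{\varphi\geq\psi+1\}$. Let $0\leq\chi\leq1$ be smooth, supported in $K'$
and equal to 1 on $K$. Both $\chi$ and $\theta/M$ are differences of
non-negative psh functions bounded by a constant. The identity
$2gh=(g+h)^2-g^2-h^2$ shows that $\chi\theta$ is a difference of psh
functions bounded by $CM$. Now $\nu-\nu'$ is a sum of $p$ terms
$\ddc(u_i-u_i')\wedge R_i$, where $R_i$ is a product of $p-1$ currents with
potentials bounded by $C_0$. An integration by parts and the
Chern-Levine-Nirenberg inequality give
$$\Big|\int\chi\theta\,\ddc(u_i-u_i')\wedge R_i\Big|
=\Big|\int(u_i-u_i')\,\ddc(\chi\theta)\wedge R_i\Big|\leq C\eta M.$$
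The first inequality follows. For the second one, take
$\theta:=1-\max(\varphi,\psi)+\max(\varphi,\psi-1)$.
\endproof

The Green function $G(\la,Z):=\lim d^{-k}\log\|F_\la^k(Z)\|$ is continuous
and psh for $Z\neq0$. It satisfies $G(\la,F_\la(Z))=d\,G(\la,Z)$, and
$G-\log\|Z\|$ is bounded over $U$. It defines a positive closed current
$\widehat T$ on $U\times\P^1$, with continuous local potentials, whose
restriction to $\{\la\}\times\P^1$ is $\mu_\la$.

A {\it marked point} is a holomorphic map $a$ from a neighbourhood of
$\overline U$ to $\P^1$. The corresponding capital letter $A$ denotes a
holomorphic lift to $\C^2\setminus\{0\}$. Define
$$a_k:=f_\la^k(a),\quad A_k:=F_\la^k(A),\quad G_a:=G(\la,A),\quad
T_a:=\ddc G_a,\quad \sigma_{a,k}:=d^{-k}a_k^*(\omega).$$
We have $T_{a_k}=d^kT_a$, so $T_a=0$ when $a$ is identically preperiodic.
The potential $d^{-k}\log\|A_k\|$ of $\sigma_{a,k}$ satisfies
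\begin{equation} \label{eq_green}
\big|d^{-k}\log\|A_k\|-G_a\big|\leq Cd^{-k}.
\end{equation}
The map $\widehat f(\la,z):=(\la,f_\la(z))$ has bounded differential. So
there is a constant $C_1\geq2$ such that
\begin{equation} \label{eq_lip}
f_\la^\#\leq C_1\qquad\mbox{and}\qquad
\sigma_{a,k+j}\leq C_1^j(\sigma_{a,k}+d^{-k}\beta).
\end{equation}
Choose a holomorphic map $A'$ with $A\wedge A'=1$. Then
$\zeta_a(\la,z):=(Z\wedge A)/(Z\wedge A')$ is a M\"obius coordinate on
$\P^1$ which depends holomorphically on $\la$ and vanishes at $a(\la)$.

In the two lemmas below, $R$ is a product of $p-1$ currents with continuous
psh potentials bounded by $C_0$, and $R=1$ if $p=1$. The first lemma is a
counterpart in parameter space of \cite[Corollary 3.9]{DS1}; see \cite{DF}
for a similar use of Hartogs' lemma.

\begin{lemma} \label{lemma_vanish}
Let $a,b$ be marked points such that $a_j\not\equiv b$ for all $j\geq1$.
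Assume that $\nu:=T_b\wedge R$ is not zero. Then the functions
$d^{-j}\log[a_j,b]$, $j\geq1$, are bounded in $L^1(K,\nu)$ and converge to
$0$ in $\nu$-measure on $K$.
\end{lemma}

\proof
The functions $u_j:=d^{-j}\log|A_j\wedge B|$ are psh and
$d^{-j}\log[a_j,b]=u_j-G_a+O(d^{-j})$. Consider a subsequence which converges
either in $L^1_{loc}$ to a psh function $u\leq G_a$, or locally uniformly to
$u\equiv-\infty$. We claim that $u=G_a$ on $\supp(T_b)$.

Let $V$ be a ball relatively compact in the open set $\{u<G_a\}$. By Hartogs'
lemma, $a_j\to b$ uniformly on $V$ along the subsequence. Hence
$a_{j+k}^*(\omega)\to b_k^*(\omega)$ on $V$ for each fixed $k$. If $\Phi$ is
a test form on $V$, then (\ref{eq_green}) gives
$$\langle a_{j+k}^*(\omega),\Phi\rangle=d^{j+k}\langle T_a,\Phi\rangle+O(1),
\qquad
\langle b_k^*(\omega),\Phi\rangle=d^k\langle T_b,\Phi\rangle+O(1),$$
uniformly in $j$ and $k$. Taking $k=0$ shows that
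$\langle T_a,\Phi\rangle=0$. Then $d^k\langle T_b,\Phi\rangle$ is bounded, so
$T_b=0$ on $V$. This proves the claim.

Since $T_b\neq0$, the case $u\equiv-\infty$ does not occur. Thus $(u_j)$ is
bounded in $L^1_{loc}$, and therefore in $L^1(K,\nu)$. It is enough to check
the convergence in measure along a subsequence with $u_j\to u$. Let
$\widetilde u_j$ and $\widetilde u$ be the maxima of $u_j$ and $u$ with the
constant $\min G_a-1$, and let $0<\alpha<1/2$. On $\supp(\nu)$, the
inequality $u_j\leq G_a-2\alpha$ is equivalent to
$\widetilde u_j\leq\widetilde u-2\alpha$. Regularize the potentials of $\nu$
on a slightly smaller ball, with uniform error $\eta$, and let $\nu'$ be the
resulting smooth measure. Lemma \ref{lemma_compare}, with
$\varphi=\widetilde u_j/\alpha$ and $\psi=\widetilde u/\alpha-2$, gives
$$\nu(K\cap\{u_j\leq G_a-2\alpha\})\leq
\nu'(K'\cap\{\widetilde u_j<\widetilde u-\alpha\})+C\eta/\alpha.$$
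The first term on the right tends to 0, and $\eta$ is arbitrary.
\endproof

\begin{lemma} \label{lemma_tail}
Let $a,c$ be marked points. There are constants $C,\gamma>0$, which depend on
$R$ only through $C_0$, such that
$$(T_a\wedge R)\big(K\cap\{[a_k,c]\leq e^{-t}\}\big)\leq Ce^{-\gamma t}
\qquad\mbox{for } 0\leq t\leq k.$$
\end{lemma}

\proof
We can assume that $t$ is large. Let $W:=K'\cap\{[a_k,c]<e^{1-t}\}$. Compare
$T_a\wedge R$ with $\sigma_{a,k+j}\wedge R$ by Lemma \ref{lemma_compare},
taking $\varphi-\psi=\log[a_k,c]+t$ with $\varphi$ the logarithm of the
modulus of the determinant of the two lifts. Here $M\leq Cd^k$ and
$\eta\leq Cd^{-k-j}$. By (\ref{eq_lip}), the quantity to be estimated is at
most
$$Cd^{-j}+C_1^j\big((\sigma_{a,k}\wedge R)(W)+Cd^{-k}\big).$$

Let $y:=\zeta_c(\la,a_k)$. We have $a_k^*(\omega)\leq C(y^*(\omega)+\beta)$,
and $|y|\leq r:=Ce^{-t}$ on $W$. The form
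$\omega_r:=\frac12\ddc\log(|z|^2+r^2)$ on $\P^1$ satisfies
$\omega\leq4r^2\omega_r$ on $\{|z|\leq r\}$. By (\ref{eq_green}),
$y^*(\omega_r)$ has a potential bounded by $C(d^k+t)\leq Cd^k$. Hence
$(\sigma_{a,k}\wedge R)(W)\leq C(r^2+d^{-k})\leq C2^{-t}$. We obtain the
bound $C(d^{-j}+C_1^j2^{-t})$, and we choose the largest $j$ with
$C_1^j\leq2^{t/2}$.
\endproof

\section{Asymptotic expansion} \label{section_expansion}

In this section and the next, we assume that the critical set of $f_\la$
consists of marked points with disjoint graphs, and we fix an integer
$\ell\geq1$. When there is no persistent relation between critical orbits,
one can take $\ell=1$ and the critical points in the following definition.

\begin{definition} \rm \label{def_adm}
A marked point $b$ is {\it admissible} if
\begin{enumerate}
\item[(a)] $b_{\ell-1}$ is a critical point, and the local degree $e_b\geq2$
of $f_\la^\ell$ at $b(\la)$ is independent of $\la$;
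\item[(b)] $b_k\not\equiv c$ for every $k\geq\ell$ and every critical point
$c$;
\item[(c)] $c_k\not\equiv b$ for every $k\geq1$ and every critical point $c$.
\end{enumerate}
\end{definition}

Fix admissible points $b^1,\ldots,b^p$ such that
$\nu:=T_{b^1}\wedge\ldots\wedge T_{b^p}$ is not zero on $U$. Fix also a
sequence satisfying (\ref{eq_seq}); objects which depend on its terms are
indexed by $n$. Define
$$N_i:=n_i-\ell,\qquad x^i_k:=b^i_{\ell+k},\qquad
D^i_k:=(f_\la^k)^\#(x^i_0),\qquad \xi_i:=\zeta_{b^i}(\la,x^i_{N_i}).$$
So $\xi_i$ vanishes exactly when $f_\la^{n_i}(b^i)=b^i$. Consider the
currents
$$S_i:=d^{-n_i}\ddc\log\max\big(|B^i_{n_i}\wedge B^i|,\
e^{-n}|B^i_{n_i}\wedge (B^i)'|\big)
\quad\mbox{and}\quad \nu_n:=S_1\wedge\ldots\wedge S_p.$$
By (\ref{eq_green}), the potential of $S_i$ differs from $G_{b^i}$ by at most
$Cnd^{-n_i}$. In particular, $\nu_n\to\nu$. The measure $\nu_n$ is supported
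in the preimage by $\xi:=(\xi_1,\ldots,\xi_p)$ of the torus of radii
$e^{-n}$. Where $\xi$ is a local biholomorphism, $d^{|\bn|}\nu_n$ is the
pull-back of the Haar probability measure of this torus.

The next theorem plays the role of \cite[Theorem 5.1]{DS1}. Tangent vectors
to $\P^1$ are measured in the spherical metric.

\begin{theorem} \label{th_expansion}
For $\ep>0$, let $E_n(\ep)$ be the set of $\la\in K$ such that
$|\xi_i(\la)|=e^{-n}$ for all $i$,
\begin{equation} \label{eq_E1}
|\log D^i_k(\la)-kL(\la)|\leq\ep n\qquad
\mbox{for } 1\leq i\leq p \mbox{ and } 0\leq k\leq N_i,
\end{equation}
and
\begin{equation} \label{eq_E2}
\sum_{i=1}^p\frac{\|dx^i_{N_i}(\la)\cdot h\|}{D^i_{N_i}(\la)}
\geq e^{-\ep n}\|h\|\qquad\mbox{for all } h\in\C^p.
\end{equation}
Then $\nu_n(K\setminus E_n(\ep))\to0$.
\end{theorem}

We first prove a weak law of large numbers.

\begin{lemma} \label{lemma_lln}
Let $a$ be a marked point such that $a_k\not\equiv c$ for every $k\geq0$ and
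every critical point $c$. Let $R_n$ be products of $p-1$ currents whose
continuous psh potentials are bounded and converge uniformly. Then for every
$\ep>0$,
$$(T_a\wedge R_n)\big(K\cap\{|\log(f_\la^k)^\#(a)-kL|\geq\ep k\}\big)\to0
\qquad\mbox{as } k,n\to\infty.$$
\end{lemma}

\proof
Let $m_n:=T_a\wedge R_n$, $m:=\lim m_n$ and $\Gamma_k(\la):=(\la,a_k(\la))$.
The currents $S_{k,n}:=d^{-k}(\Gamma_k)_*(R_n)$ on $U\times\P^1$ are positive,
closed and of bidimension $(1,1)$. As $k,n\to\infty$, we have
$S_{k,n}\wedge\beta\to0$ and
$\pi_*(S_{k,n}\wedge\omega)=\sigma_{a,k}\wedge R_n\to m$. So their masses are
locally bounded. By the Cauchy-Schwarz inequality, a limit value $S$ vanishes
on the forms whose restrictions to the fibers $\{\la\}\times\P^1$ are zero.
Modulo such forms and a $\ddc$-exact form, every test form is equal to
$g(\la)\omega$ for some function $g$. It follows that
$S=\int[\{\la\}\times\P^1]\,dm(\la)$. Since $\widehat T$ has continuous
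potentials and $\Gamma_k^*(\widehat T)=d^kT_a$, we get
\begin{equation} \label{eq_joint}
(\Gamma_k)_*(m_n)=S_{k,n}\wedge\widehat T\longrightarrow
\widehat m:=\int\delta_\la\otimes\mu_\la\,dm(\la).
\end{equation}

Let $H$ be continuous on $\overline U\times\P^1$. The function
$\overline H(\la):=\int H(\la,\cdot)d\mu_\la$ is continuous. Put
$H_j:=j^{-1}\sum_{i<j}H\circ\widehat f^i$. The function $H_k\circ\Gamma_0$
differs from $k^{-1}\sum_{i<k}H_j\circ\Gamma_i$ by $O(j/k)$. So
(\ref{eq_joint}) implies, for every $j$,
$$\limsup_{k,n\to\infty}\int_K|H_k\circ\Gamma_0-\overline H|\,dm_n
\leq\int_{K'\times\P^1}|H_j-\overline H|\,d\widehat m.$$
The right-hand side tends to 0 as $j\to\infty$, because each $\mu_\la$ is
ergodic. Hence the left-hand side is zero.

We apply this to $h_t:=\max(h,-t)$, where $h(\la,z):=\log f_\la^\#(z)$. By
Dini's theorem, $\overline{h_t}\to L$ uniformly on $K$ as $t\to\infty$. It
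remains to show that, for $t$ large,
$k^{-1}\sum_{i<k}(h_t-h)\circ\Gamma_i$ is small outside a set of small
$m_n$-measure when $k,n$ are large.

Let $W_i$ be the set of $\la\in K$ such that $[a_i,c]\leq e^{-i}$ for some
critical point $c$. By Lemma \ref{lemma_tail},
$\sum_{i\geq i_0}m_n(W_i)\leq Ce^{-\gamma i_0}$. If $h(\la,z)<-s$, then
$[z,c]\leq Ce^{-s/(2d-2)}$ for some $c$. The same lemma therefore gives
$\gamma'>0$ such that the set $\{h\circ\Gamma_i<-s\}$ has $m_n$-measure at
most $Ce^{-\gamma's}$ in $K\setminus W_i$, for all $s\geq0$. Consequently,
$$\int_{K\setminus W_i}(h_t-h)\circ\Gamma_i\,dm_n\leq Ce^{-\gamma't}$$
uniformly in $i$ and $n$. With $i_0$ and $t$ large, Markov's inequality
handles the terms $i\geq i_0$. For fixed $i<i_0$, the compact sets
$K\cap\{h\circ\Gamma_i\leq-s\}$ decrease, as $s\to\infty$, to a subset of a
proper analytic set. This set has zero $m$-measure. Since $m_n\to m$, the
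function $k^{-1}h\circ\Gamma_i$ tends to 0 in $m_n$-measure as
$k,n\to\infty$. This completes the proof.
\endproof

\begin{lemma} \label{lemma_transversal}
Let $s_k(\la)$ be the smallest singular value of the differential of
$(x^1_k,\ldots,x^p_k)$ at $\la$. If $k\to\infty$ and $k\leq\kappa n/2$, then
$\nu_n(K\cap\{s_k\leq d^{k/4}\})\to0$.
\end{lemma}

\proof
Let $X^i$ be the lift $B^i_{\ell+k}$ of $x^i_k$, and let $W$ be the
holomorphic matrix with rows $X^i\wedge dX^i$. In orthonormal bases, the
differential is the matrix $\widetilde W$ obtained by dividing the $i$-th row
by $\|X^i\|^2$. Its entries are $O(C^k)$. Let $Q$ be the maximum of 1 and of
the moduli of the minors of order $p-1$ of $\widetilde W$. By Cramer's rule,
$s_k\leq d^{k/4}$ implies $|\det\widetilde W|\leq pd^{k/4}Q$. The last
inequality reads $\varphi\leq\psi$ with
$$\varphi:=\log|\det W|,\qquad
\psi:=\log\Big(pd^{k/4}Q\prod_i\|X^i\|^2\Big).$$
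These functions are psh, as $\psi$ is a maximum of psh functions, and we can
take $M=Cd^k$ in Lemma \ref{lemma_compare}.

Write $\sigma^i_k:=\sigma_{b^i,\ell+k}$ and compare $\nu_n$ with
$\bigwedge_i\sigma^i_{k+j}$. The error is at most
$C(d^{-j}+nd^{-\kappa n/2})$. By (\ref{eq_lip}), on $K'$ the measure
$C_1^{-pj}\bigwedge_i\sigma^i_{k+j}$ is bounded by $\bigwedge_i\sigma^i_k$
plus a measure of mass $O(d^{-k})$. On $\{\varphi<\psi+1\}$ we have
$$\bigwedge_i\sigma^i_k\leq Cd^{-pk}|\det\widetilde W|^2\beta^p
\leq Cd^{-pk+k/2}Q^2\beta^p.$$
Moreover,
$$\int_{K'}Q^2\beta^p\leq C+C\sum_i\int_{K'}\beta\wedge
\bigwedge_{l\neq i}(x^l_k)^*(\omega)\leq Cd^{(p-1)k}.$$
The measure in the lemma is thus at most
$C(d^{-j}+nd^{-\kappa n/2}+C_1^{pj}d^{-k/2})$. Take the largest $j$ such that
$C_1^{pj}\leq d^{k/4}$.
\endproof

\noindent
{\bf Proof of Theorem \ref{th_expansion}.}
We can assume that $\ep<1$. We begin with (\ref{eq_E1}). Fix $i$ and drop it
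from the notation $b^i,x^i_k,D^i_k,N_i$. Let $X_k$ now denote the lift
$B_{\ell+k}$ of $x_k$. We have
$$\log D_k=\big(\log|\det DF_\la^k(X_0)|+2\log\|X_0\|\big)
-\big(k\log d+2\log\|X_k\|\big).$$
Since $L$ is psh, the sets $\{\log D_k\leq kL-\ep n\}$ and
$\{\log D_k\geq kL+\ep n\}$ have the form required in Lemma
\ref{lemma_compare}, with $M=C(d^k+n)$. Put $R_n:=\bigwedge_{l\neq i}S_l$ and
compare $\nu_n=S_i\wedge R_n$ with $T_b\wedge R_n=d^{-\ell}T_{x_0}\wedge R_n$.
Lemma \ref{lemma_lln} applies to $x_0$ by Definition \ref{def_adm}(b). For
$k\leq N$ with $k\to\infty$, we obtain
\begin{equation} \label{eq_transfer}
\nu_n\big(K\cap\{|\log D_k-kL|\geq\ep n\}\big)\leq Cnd^{k-N}+o(1).
\end{equation}
Fix a large constant $\Xi$ and let $j_0$ be the least integer such that
$d^{j_0}\geq\Xi n$. For $k=N-j_0$, the right-hand side is at most
$C/\Xi+o(1)$.

The last $j_0$ iterates need another argument. We claim that for each
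critical point $c$,
\begin{equation} \label{eq_end}
\sum_{j=1}^{j_0}\nu_n\big(K\cap\{[c_j,b]\leq e^{-\ep n}\}\big)\to0.
\end{equation}
Use Lemma \ref{lemma_compare} with $M=O(n)$ and $\eta=O(nd^{-\kappa n})$. It
allows us to replace $\nu_n$, $K$ and $e^{-\ep n}$ by $\nu$, $K'$ and
$e^{1-\ep n}$. For $j=j_0-l$ and $n$ large, on the resulting set we have
$|d^{-j}\log[c_j,b]|\geq\ep d^{l-1}/(2\Xi)$. Lemma \ref{lemma_vanish} applies
by Definition \ref{def_adm}(c). It shows that the $\nu$-measure of this set
is $O(d^{-l})$ uniformly in $n$, and tends to 0 for each fixed $l$. Dominated
convergence gives (\ref{eq_end}).

Consider $\la\in K\cap\supp(\nu_n)$ outside the sets in (\ref{eq_end}). Since
$[x_N,b]\leq Ce^{-n}$, the disc of center $x_N$ and radius $e^{-\ep n}/2$
contains no critical value of $f_\la^{j_0}$. On this disc, consider the
inverse branch of $f_\la^{j_0}$ which sends $x_N$ to $x_{N-j_0}$. By
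(\ref{eq_lip}), its image omits a disc of radius $C^{-1}C_1^{-j_0}$ centered
at a preimage of the antipode of $x_N$. Rotate this center to infinity and
apply Cauchy's inequality. We get $D_N/D_{N-j_0}\geq C^{-1}C_1^{-j_0}e^{-\ep n}$.
This quotient is also at most $C_1^{j_0}$, and $j_0=O(\log n)$.

Fix an integer $q\geq1/\ep$. It follows from the above that
$|\log D_k-kL|\leq3\ep n$ for all the indices $k=\lfloor sN/q\rfloor$,
$0\leq s\leq q$, outside a set of $\nu_n$-measure at most $C/\Xi+o(1)$. The
sequence $\log D_k-k\log C_1$ is non-increasing. So the same inequality, with
$C\ep n$ on the right, holds for all $0\leq k\leq N$. The constants $C$ are
independent of $\ep$ and $\Xi$, which are arbitrary. We conclude that for
every $\ep>0$, (\ref{eq_E1}) holds outside a set of measure $o(1)$.

We turn to (\ref{eq_E2}). Choose $0<\delta\leq\kappa/2$ with
$C_1^\delta\leq e^\ep$, and put $k:=\lfloor\delta n\rfloor$. Choose
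$0<\ep'<\frac1{10}\delta\log d$. Outside a set of measure $o(1)$, we have
$s_k>d^{k/4}$ by Lemma \ref{lemma_transversal}, and (\ref{eq_E1}) holds with
$\ep'$. The chain rule gives $dx^i_{j+1}=Df_\la(x^i_j)\,dx^i_j+O(1)$. Hence
$$\big\|Df_\la^{N_i-k}(x^i_k)^{-1}dx^i_{N_i}-dx^i_k\big\|
\leq C\sum_{j=k+1}^{N_i}\frac{D^i_k}{D^i_j}\leq Cne^{2\ep'n}=o(d^{k/4}).$$
For $n$ large, we deduce that
$\sum_i(D^i_k/D^i_{N_i})\|dx^i_{N_i}\cdot h\|\geq\|h\|$. Since
$D^i_k\leq C_1^k\leq e^{\ep n}$, this implies (\ref{eq_E2}).
\hfill$\square$

\section{Construction of cycles} \label{section_cycles}

We keep the notation of Section \ref{section_expansion} and write
$e_i:=e_{b^i}\leq d^\ell$. Fix $\ep>0$ such that
\begin{equation} \label{eq_eps}
20\,d^\ell\ep<c_0:=\min\Big(1,\frac{\kappa\log d}{4}\Big).
\end{equation}

\begin{proposition} \label{prop_cycles}
For $n$ large enough, $\xi$ is a local biholomorphism at every
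$\la_0\in E_n(\ep)$, and one can associate to $\la_0$ a finite set $Z(\la_0)$
of isolated solutions of (\ref{eq_system}) with the following properties.
\begin{enumerate}
\item[{\rm (1)}] The sum of their multiplicities is $\prod_i(e_i-1)$.
\item[{\rm (2)}] If $(\la,z_1,\ldots,z_p)\in Z(\la_0)$, then
$\|\la-\la_0\|$ and $[z_i,b^i(\la)]$ are at most $e^{-\ep n}$. The point
$z_i$ has exact period $n_i$, and it is the only point $z$ of its cycle such
that
\begin{equation} \label{eq_mark}
f_\la^\#(f_\la^{\ell-1}(z))<e^{-3\ep n}\leq f_\la^\#(f_\la^k(z))
\qquad\mbox{for } \ell\leq k<n_i.
\end{equation}
\item[{\rm (3)}] If $\la_0\neq\la_0'$ and $\xi(\la_0)=\xi(\la_0')$, then
$Z(\la_0)$ and $Z(\la_0')$ are disjoint.
\end{enumerate}
\end{proposition}

All the estimates below are uniform in $\la_0\in E_n(\ep)$ and hold for $n$
large. Put $r:=e^{-6\ep n}$ and $D^i:=D^i_{N_i}(\la_0)$. By (\ref{eq_E1}) and
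the inequality $L\geq\frac12\log d$, we have $D^i\geq e^{c_0n}$. We use the
coordinate $\zeta_{b^i}$ near $b^i(\la)$ and the coordinate $\zeta_{x^i_0}$
near $x^i_0(\la)$.

\begin{lemma} \label{lemma_branch}
There is a holomorphic function $H_i(\la,z)$, defined for $\|\la-\la_0\|<r$
and $|z|<r$, which represents in these coordinates an inverse branch of
$f_\la^{N_i}$. It satisfies $H_i(\la,\xi_i(\la))=0$ for $\la$ near $\la_0$,
and
$$|H_i|\leq1,\qquad C^{-1}\leq D^i\,|\partial_zH_i|\leq C.$$
Moreover, $f_\la^\#\geq e^{-3\ep n}$ at the first $N_i$ points of the orbit
of any point in the image of this branch.
\end{lemma}

\proof
We drop the index $i$, and evaluate $x_k$ and $D_k$ at $\la_0$. For each $k$,
take an affine coordinate centered at $x_k$, obtained by a rotation of the
sphere. Let $g_{\la,k}$ be the expression of $f_\la$ in the coordinates at
$x_k$ and $x_{k+1}$. The number $\alpha_k:=g'_{\la_0,k}(0)$ satisfies
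$|\alpha_k|=D_{k+1}/D_k\geq e^{-2\ep n}$ for $k<N$. Put $\delta:=e^{-3\ep n}$.
For $|y|\leq\delta$ and $\|\la-\la_0\|<r$, we have
$$|g'_{\la,k}(y)-\alpha_k|\leq C\delta\leq|\alpha_k|/n
\qquad\mbox{and}\qquad |g_{\la,k}(0)|\leq Cr.$$
So on the disc $\{|y|<\delta\}$, the map $g_{\la,k}$ multiplies distances by
at least $(1-1/n)|\alpha_k|$. Its image contains the disc of center
$g_{\la,k}(0)$ and radius $(1-1/n)|\alpha_k|\delta$.

A point with $|\zeta_b|<r$ has coordinate $|y_N|\leq r_N:=Cr$ at $x_N$,
because $|\xi(\la_0)|=e^{-n}<r$. Define by descending induction
$$r_k:=\frac{r_{k+1}+Cr}{(1-1/n)|\alpha_k|}.$$
Since $(1-1/n)^{-N}$ is bounded, (\ref{eq_E1}) gives for $k<N$
$$r_k\leq Cr\sum_{j=k+1}^N\frac{D_k}{D_j}\leq Cn\,e^{-4\ep n}<\delta.$$
Therefore, a point with $|y_{k+1}|\leq r_{k+1}$ has a unique preimage $y_k$
in $\{|y|<\delta\}$, and $|y_k|\leq r_k$. These preimages depend
holomorphically on $(\la,z)$. Let $H(\la,z)$ be the point $y_0$, read in the
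coordinate $\zeta_{x_0}$. The bounds on $H$, $\partial_zH$ and $f_\la^\#$
follow from the construction and the estimate for $g'_{\la,k}$. For $\la$
close enough to $\la_0$, the points $x_k(\la)$ lie in the discs
$\{|y|<\delta\}$. Uniqueness then gives $H(\la,\xi(\la))=0$.
\endproof

\noindent
{\bf Proof of Proposition \ref{prop_cycles}.}
Let $a:=\xi(\la_0)$. We have
$|d\xi_i\cdot h|\geq C^{-1}\|dx^i_{N_i}\cdot h\|-C\|h\|$ at $\la_0$. Since
$D^i\geq e^{c_0n}$, (\ref{eq_E2}) implies that
$\sum_i|d\xi_i\cdot h|/D^i\geq C^{-1}e^{-\ep n}\|h\|$. In particular, $\xi$
is a local biholomorphism at $\la_0$.

Define $\Theta_i(\la):=H_i(\la,a_i)$ and $\Theta:=(\Theta_1,\ldots,\Theta_p)$.
By Lemma \ref{lemma_branch}, $\Theta(\la_0)=0$ and
$d\Theta_i=-\partial_zH_i\,d\xi_i$ at $\la_0$. So
$\|d\Theta(\la_0)\cdot h\|\geq C^{-1}e^{-\ep n}\|h\|$. As $\Theta$ is bounded
on a ball of radius $r$, it differs from its linear part by at most
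$Cr^{-2}\|\la-\la_0\|^2$. With $r_1:=e^{-14\ep n}$, we obtain
\begin{equation} \label{eq_theta}
\|\Theta(\la)\|\geq C^{-1}e^{-\ep n}\|\la-\la_0\|
\qquad\mbox{for } \|\la-\la_0\|\leq2r_1.
\end{equation}

In our coordinates, $f_\la^\ell$ is given near $b^i$ by
$Q_i(\la,z)=z^{e_i}q_i(\la,z)$, where $q_i(\la,0)$ does not vanish on
$\overline U$. Put $r_2:=e^{-8\ep n}$, and let $\Omega$ be the domain defined
by $\|\la-\la_0\|<r_1$ and $|z_i|<r_2$, $1\leq i\leq p$. Let $Z(\la_0)$ be
the set of solutions in $\Omega$ of
\begin{equation} \label{eq_local}
(H_i-Q_i)(\la,z_i)=0,\qquad
(\partial_zQ_i-w_i\,\partial_zH_i)(\la,z_i)=0,\qquad 1\leq i\leq p.
\end{equation}
We compare this system with
\begin{equation} \label{eq_model}
\Theta_i(\la)=0,\qquad \partial_zQ_i(\la,z_i)=0,\qquad 1\leq i\leq p.
\end{equation}
On $\overline\Omega$ we have
$|H_i-Q_i-\Theta_i|\leq C(e^{-c_0n}+r_2^2)\leq Ce^{-16\ep n}$, whereas
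$\|\Theta\|\geq C^{-1}e^{-15\ep n}$ when $\|\la-\la_0\|=r_1$. When
$|z_i|=r_2$, we have $|\partial_zQ_i|\geq C^{-1}e^{-8d^\ell\ep n}$, whereas
$|w_i\partial_zH_i|\leq e^{-c_0n+o(n)}$. By (\ref{eq_eps}), the linear
homotopy between the two systems has no zero on $\partial\Omega$. The only
solution of (\ref{eq_model}) in $\overline\Omega$ is $(\la_0,0)$, and its
multiplicity is $\prod(e_i-1)$. By Rouch\'e's theorem in several variables,
$Z(\la_0)$ is finite and has the same total multiplicity.

Consider a solution. The first equation in (\ref{eq_local}) says that
$f_\la^\ell(z_i)$ is the image of $z_i$ by an inverse branch of
$f_\la^{N_i}$. So $f_\la^{n_i}(z_i)=z_i$. The point $f_\la^{\ell-1}(z_i)$ is
within $Cr_2$ of a critical point. Together with Lemma \ref{lemma_branch},
this gives (\ref{eq_mark}) for $z=z_i$. Suppose that $f_\la^j(z_i)$ also
satisfies (\ref{eq_mark}) for some $0<j<n_i$. Then $\ell-1+j\geq n_i$.
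Exchanging the two points gives $\ell-1+(n_i-j)\geq n_i$. This is impossible
when $n_i>2\ell$. So the period is exactly $n_i$ and (2) holds.

Near the solution, let $\Phi_\la$ be the expression of $f_\la^{N_i}$. It is
locally invertible and $\Phi_\la(H_i(\la,z))=z$. Hence
$f_\la^{n_i}(z)-z=\Phi_\la(Q_i)-\Phi_\la(H_i)$ is the product of $Q_i-H_i$ by
a unit. Modulo this function, $(f_\la^{n_i})'$ equals
$\partial_zQ_i/\partial_zH_i$. So (\ref{eq_local}) and (\ref{eq_system})
define the same ideal near the solution. This proves (1).

Finally, assume that $\xi(\la_0')=a$ and that $Z(\la_0)$ and $Z(\la_0')$
have a common point $(\la,z_1,\ldots,z_p)$. Then $\|\la_0-\la_0'\|<2r_1$. The
branches $H_i$ and $H_i'$ associated with $\la_0$ and $\la_0'$ take the same
value $Q_i(\la,z_i)$ at $(\la,z_i)$. So they agree near this point, and
therefore on the intersection of their domains, which is convex. It follows
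that $\Theta_i(\la_0')=H_i'(\la_0',a_i)=0$ for all $i$. By (\ref{eq_theta}),
$\la_0'=\la_0$.
\hfill$\square$

\section{Convergence towards the bifurcation current}

The following lower bound requires no global hypothesis.

\begin{proposition} \label{prop_lower}
Let $(f_\la)_{\la\in\Lambda}$ be any holomorphic family with
$\dim\Lambda=p$. Let $\chi\geq0$ be a continuous function with compact
support. Then, along any sequence satisfying (\ref{eq_seq}),
$$\liminf d^{-|\bn|}\big\langle[\Per_\bn(\bw)],\chi\big\rangle
\geq\langle\Tb^p,\chi\rangle.$$
\end{proposition}

The problem is local, and $\Tb^p$ has no mass on proper analytic sets. So we
may remove such a set and then restrict to a small ball $U$, and we may do
this several times. In particular, we can assume that the critical points
are marked and have disjoint graphs. They then have constant local degrees
$\deg_c f$.

\begin{lemma} \label{lemma_decomposition}
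After one more such reduction, there are an integer $\ell\geq1$ and a finite
set ${\cal B}$ of admissible marked points, with disjoint graphs, such that
$\Tb=\sum_{b\in{\cal B}}(e_b-1)T_b$.
\end{lemma}

\proof
DeMarco's formula \cite{DeMarco2} says that $\Tb=\sum_c(\deg_cf-1)T_c$. Call
a critical point $c$ {\it terminal} if no $c_k$ with $k\geq1$ is identically
equal to a critical point. A critical point $c'$ with $T_{c'}\neq0$ is not
identically preperiodic, so its orbit contains exactly one terminal point. A
terminal point $c$ is not periodic. So for given $c'$ and $c$, the relation
$c'_j\equiv c$ holds for at most one $j\geq0$. Let $J\geq0$ be an upper bound
for these finitely many integers, and put $\ell:=J+1$.

Let ${\cal B}$ be the union of the sets $f^{-J}(c)$ with $c$ terminal. After
a reduction as above, it consists of marked points with disjoint graphs, at
which $f^\ell$ has constant local degree. Conditions (a) and (b) of
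Definition \ref{def_adm} are clear, and (c) follows from the choice of $J$.
For $c$ terminal, we have at a generic parameter
\begin{align*}
\sum_{b\in f^{-J}(c)}(e_b-1)
&=\sum_{i=0}^J\ \sum_{b\in f^{-J}(c)}(\deg_bf^i)(\deg_{b_i}f-1)\\
&=\sum_{i=0}^J\ \sum_{c':\,c'_{J-i}\equiv c}d^i(\deg_{c'}f-1).
\end{align*}
In these sums, $T_b=d^{-J}T_c$ and $T_{c'}=d^{i-J}T_c$. Multiply by
$d^{-J}T_c$ and add over the terminal points.
\endproof

\noindent
{\bf Proof of Proposition \ref{prop_lower}.}
By Lemma \ref{lemma_decomposition},
\begin{equation} \label{eq_power}
\Tb^p=\sum_{(b^1,\ldots,b^p)\in{\cal B}^p}\ \prod_i(e_{b^i}-1)\
T_{b^1}\wedge\ldots\wedge T_{b^p}.
\end{equation}
Let $K:=\supp(\chi)\subset U$. Fix $\ep$ as in (\ref{eq_eps}), and put
$\chi_\alpha:=\max(\chi-\alpha,0)$ with $\alpha>0$. Consider a $p$-tuple
whose term in (\ref{eq_power}) is not zero, and the associated measures
$\nu$ and $\nu_n$. Since $\nu_n\to\nu$, Theorem \ref{th_expansion} gives
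$\int_{E_n(\ep)}\chi_\alpha d\nu_n\to\int\chi_\alpha d\nu$. The map $\xi$ is
a local biholomorphism on $E_n(\ep)$. So the first integral is the average,
over $a$ in a torus, of
$$d^{-|\bn|}\sum_{\la_0\in E_n(\ep),\ \xi(\la_0)=a}\chi_\alpha(\la_0).$$
Choose $a$ for which this quantity is at least its average.

By Proposition \ref{prop_cycles}, the corresponding sets $Z(\la_0)$ are
disjoint and have total multiplicity $\prod(e_{b^i}-1)$. For $n$ large, we
have $\chi(\la)\geq\chi_\alpha(\la_0)$ at each of their points. Moving each
$z_i$ along its cycle gives $n_1\cdots n_p$ isolated solutions of
(\ref{eq_system}). They have the same multiplicity, since $\widehat f$ induces
an automorphism of the analytic space $\{f_\la^{n_i}(z)=z\}$ which preserves
the multiplier. By Proposition \ref{prop_cycles}(2), the cycle determines
$z_i$, and $z_i$ determines $b^i$. So no solution is obtained twice, even
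from different $p$-tuples. Adding the contributions, we get
$$\liminf d^{-|\bn|}\big\langle[\Per_\bn(\bw)],\chi\big\rangle
\geq\langle\Tb^p,\chi_\alpha\rangle.$$
We conclude by letting $\alpha\to0$.
\hfill$\square$

\bigskip

\noindent
{\bf Proof of Theorems \ref{th_main} and \ref{th_main_bis}.}
The convergence of currents is a local property. So we can replace $\Lambda$
by an affine Zariski open set, embedded as a closed subvariety of $\C^s$.
Assume first that $\dim\Lambda=p$. By Proposition \ref{prop_upper}, the
measures $d^{-|\bn|}[\Per_\bn(\bw)]$ have bounded mass, and the mass of any
limit value is at most the finite mass of $\Tb^p$. By Proposition
\ref{prop_lower}, this limit value dominates $\Tb^p$. Hence it equals
$\Tb^p$.

Assume now that $q:=\dim\Lambda-p$ is positive. Every test form of bidegree
$(q,q)$ on $\Lambda$ is a finite sum of forms $\chi\,y^*(dV)$, where $\chi$
is a test function, $y:\C^s\to\C^q$ is linear and $dV$ is the volume form of
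$\C^q$. For almost every $t$, the set $Y_t:=\Lambda\cap y^{-1}(t)$ is empty
or is smooth of pure dimension $p$, and $\deg Y_t\leq\deg\Lambda$. For almost
every $t$, the fiber of $y\circ\pi$ meets the cycle $Z$ of Section
\ref{section_loci} transversally, at smooth points of the set of solutions of
(\ref{eq_system}). The components of dimension larger than $q$ give no
isolated point in this fiber. Therefore,
$$\big\langle[\Per_\bn(\bw)],\chi\,y^*(dV)\big\rangle
=\int\big\langle[\Per_\bn(\bw)]_{Y_t},\chi\big\rangle\,dV(t).$$
The same formula holds for $\Tb^p$, because $L$ is continuous. Apply the
first case to the components of $Y_t$. Proposition \ref{prop_upper} bounds
the normalized masses uniformly in $t$, and dominated convergence completes
the proof of Theorem \ref{th_main_bis}. Theorem \ref{th_main} is a particular
case.
\hfill$\square$

\section{Non-algebraic families}

In codimension 1, the maximum principle can take the place of the degree
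count. Here $(f_\la)_{\la\in\Lambda}$ is a holomorphic family over any
connected manifold.

\begin{theorem} \label{th_potential}
Let $(w_n)$ be complex numbers with $\log^+|w_n|=o(n)$. Assume that there is
a parameter $\la_0$ such that, for $n$ large, every root $\rho$ of
$P_n(\la_0,\cdot)$ satisfies $|\rho-w_n|\geq1$. Then
$d^{-n}\log|P_n(\cdot,w_n)|$ converges to $L$ in $L^1_{loc}(\Lambda)$. In
particular, $d^{-n}[\Per_n(w_n)]\to\Tb$.
\end{theorem}

\proof
Let $u_n:=d^{-n}\log|P_n(\cdot,w_n)|$. For all $\rho,w\in\C$ we have
$$\log|w-\rho|\leq\log^+|\rho|+\log(1+|w|),$$
and when $|w-\rho|\geq1$ we also have
$$\log|w-\rho|\geq\log^+|\rho|-\log(1+|w|).$$
The polynomial $P_n(\la,\cdot)$ has $O(d^n/n)$ roots. So Theorem
\ref{th_gov} implies that $u_n\leq L+o(1)$ locally uniformly, and that
$u_n(\la_0)\to L(\la_0)$. Hence the functions $u_n$, for $n$ large, form a
relatively compact family in $L^1_{loc}$. Any limit value is a psh function
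$u\leq L$ with $u(\la_0)=L(\la_0)$.

In a chart, consider the complex lines with a given direction. On almost all
of them, none of these functions $u_n$ is identically $-\infty$. Apply
Proposition \ref{prop_lower} on such lines and integrate, using Fatou's
lemma. As the direction is arbitrary, we obtain $\ddc u\geq\ddc L$. Since $L$
is continuous, $u-L$ is psh. It is non-positive and vanishes at $\la_0$. By
the maximum principle, $u=L$.
\endproof

\noindent
{\bf Proof of Theorem \ref{th_hol}.}
A hyperbolic or postcritically finite map has no indifferent cycle and only
finitely many attracting cycles. It expands a metric, possibly an orbifold
metric, near its Julia set. So for $n$ large, all the roots of
$P_n(\la_0,\cdot)$ have modulus at least $\theta^n$ for some $\theta>1$.
Theorem \ref{th_potential} applies.
\hfill$\square$

\begin{remark} \rm
The convergence of the potentials does require some hypothesis. Let
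$g_\theta(z):=e^{2\pi i\theta}z+z^2$. If $\theta$ is rational with
denominator $q\geq2$, then $P_q(g_\theta,1)=0$. By Baire's theorem, there are
real numbers $\theta$ such that $|P_q(g_\theta,1)|<\exp(-q2^q)$ for
infinitely many $q$. For the constant family $g_\theta$ and $w=1$, the
potentials then tend to $-\infty$ along a subsequence.
\end{remark}

\end{document}
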